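\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Sharp rates of exponential dynamical localization]{Exponential Dynamical Localization:\\ Sharp Rates and the Arithmetic Transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the supercritical almost Mathieu operator has exponential dynamical localization in expectation (EDL) if and only if $\ln\lambda>2\beta(\alpha)$. For every irrational $\alpha$, its lower and upper decay rates are $\max\{0,\ln\lambda-2\beta(\alpha)\}$ and $\ln\lambda$. The decay estimates extend to all long-range operators on $\ell^2(\Z)$ with cosine potential and subcritical dual. On $\ell^2(\Z^d)$ we prove EDL at large coupling for all Bruno frequencies, and for the Laplacian we find the rate up to an additive constant.
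\end{abstract}

\maketitle

\section{Introduction}

A wave packet in a sufficiently disordered medium does not spread. The best known mathematical form of this statement is Anderson localization (AL): pure point spectrum with exponentially decaying eigenfunctions. Physical consequences such as the decay of correlations need more, namely bounds on the time evolution that survive averaging over the disorder \cite{AG}.

Let $(H_\theta)$ be an ergodic family of bounded self-adjoint operators on $\ell^2(\Z^d)$ over a probability space $(\Theta,\mathbb P)$. Write $|n|=\sum|n_i|$ and $\la n\ra=1+|n|$. Put
\[
D_\theta(n)=\sup_{t\in\R}|\la\delta_n,e^{-itH_\theta}\delta_0\ra|,\qquad
Q_\theta(n)=\sup_{|f|\le1}|\la\delta_n,f(H_\theta)\delta_0\ra| .
\]
The lower and upper \emph{decay rates in expectation}, $\gamma_-$ and $\gamma_+$, are the lower and upper limits of
\[
-\frac1{|n|}\ln\int D_\theta(n)\,d\mathbb P\qquad(|n|\to\infty).
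\]
The family has \emph{exponential dynamical localization in expectation} (EDL) if $\gamma_->0$. In \cite{JK,JKL} the rates are defined with the eigenfunction correlator $Q\ge D$. We bound $Q$ from above and $D$ from below, so our results hold with either definition.

We study the quasi-periodic long-range operators
\begin{equation}\label{long}
(L_{V,\lambda,\alpha,\theta}u)(n)=\sum_{k\in\Z^d}V_k\,u(n-k)+2\lambda\cos2\pi(\theta+n\cdot\alpha)\,u(n),\qquad\theta\in\T .
\end{equation}
Here $\lambda>0$, the vector $(1,\alpha)$ is rationally independent, and the $V_k$ are the Fourier coefficients of a real analytic function $V:\T^d\to\R$. We write $V\in C_h^\omega(\T^d,\R)$ if $V$ is bounded and holomorphic on $\max_i|\Im x_i|<h$, and $|V|_h$ for its supremum norm there.

\subsection{EDL for quasi-periodic long-range operators}
Ge, You and Zhou \cite{GYZ} proved that $\gamma_-\ge2\pi(h-\e)$ when $\alpha$ is Diophantine and $\lambda>\lambda_0(\alpha,V,d,\e)$. For Diophantine frequencies, later work gave arithmetic descriptions of the localized phases \cite{GY,GYZ2}, polynomial analogues of EDL for power-law hopping \cite{CLSW}, and AL for potentials other than the cosine \cite{CSZ,WYZ}. Our first theorem removes the Diophantine condition from the result of \cite{GYZ}.

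Let $\|x\|=\operatorname{dist}(x,\Z)$ and $\Omega(K)=\max_{0<|k|\le K}\|k\cdot\alpha\|^{-1}$. We call $\alpha$ \emph{Bruno} if $\int_1^\infty K^{-2}\ln\Omega(K)\,dK<\infty$. For $d=1$, let $p_j/q_j$ be the convergents of $\alpha$ and
\[
\beta=\beta(\alpha)=\limsup_{j\to\infty}\frac{\ln q_{j+1}}{q_j}.
\]

\begin{Theorem}\label{T1}
Let $V\in C^\omega_h(\T^d,\R)$ and $0<\e<h$.
\begin{enumerate}
\item If $\alpha$ is Bruno and $\lambda>C(\alpha,\e)|V|_h$, then $\gamma_-\ge2\pi(h-\e)$.
\item If $d=1$ and $\lambda>C(\e)|V|_h$, then $\gamma_-\ge2\pi(h-\e)-2\beta(\alpha)$ for every irrational $\alpha$.
\end{enumerate}
\end{Theorem}

The coefficient $2$ of $\beta$ cannot be lowered, as Theorem \ref{T4} shows. Part (2) comes from a result valid at every coupling. Let $h_*\ge0$ be the width of the largest strip on which the dual Schr\"odinger cocycles are holomorphic and have zero Lyapunov exponent at all energies in the spectrum (see Section \ref{global}).

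\begin{Theorem}\label{T2}
Let $d=1$. For every irrational $\alpha$ we have $\gamma_-\le2\pi h_*\le\gamma_+$. If $\beta(\alpha)<\infty$, then
\[
\gamma_-\ge2\pi h_*-2\beta(\alpha).
\]
In particular, if $\beta(\alpha)=0$, then $\gamma_-=2\pi h_*$.
\end{Theorem}

For Diophantine $\alpha$ and subcritical dual, EDL with an unspecified rate was deduced in \cite[Theorem 7.1]{GYZ} from Avila's almost reducibility theorem. Our proof does not use that theorem.

\subsection{EDL for quasi-periodic Schr\"odinger operators on $\ell^2(\Z^d)$}
For $V=\sum_i2\cos2\pi x_i$ the hopping term is the lattice Laplacian $\Delta$. The bound in \cite{GYZ} is then $\gamma_-\ge(1-\e)\ln\lambda$, for Diophantine $\alpha$ and large $\lambda$. We show that the loss is bounded.

\begin{Theorem}\label{T3}
Let $\alpha$ be Bruno. For all $\lambda>0$, the operators $\Delta+2\lambda\cos2\pi(\theta+n\cdot\alpha)$ satisfy
\[
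\ln\lambda-C(\alpha)\le\gamma_-\le\gamma_+\le\ln(\lambda+d).
\]
\end{Theorem}

\subsection{EDL for almost Mathieu operators}
When $d=1$ this is the almost Mathieu operator, and we obtain a complete answer.

\begin{Theorem}\label{T4}
For every $\lambda>1$ and every irrational $\alpha$, the almost Mathieu operator has
\[
\gamma_-=\max\{0,\ln\lambda-2\beta(\alpha)\},\qquad\gamma_+=\ln\lambda .
\]
Thus EDL holds if and only if $\ln\lambda>2\beta(\alpha)$. If $\ln\lambda<2\beta(\alpha)$, then for some finite $s$
\begin{equation}\label{sdl}
\int_\T\sup_t\sum_n\la n\ra^s\,|\la\delta_n,e^{-itH_\theta}\delta_0\ra|\,d\theta=\infty .
\end{equation}
\end{Theorem}

For Diophantine $\alpha$ and $\lambda>1$, AL for a.e.\ $\theta$ is due to Jitomirskaya \cite{J}, and Germinet and Jitomirskaya \cite{GJ} proved that all the integrals in \eqref{sdl} are finite. Jitomirskaya and Kr\"uger \cite{JK} proved EDL when $\beta(\alpha)$ is below an unspecified threshold depending on $\lambda$. They asked whether $\gamma_-=\gamma_+$ in general. Jitomirskaya, Kr\"uger and Liu \cite{JKL} proved $\gamma_\pm=\ln\lambda$ for Diophantine $\alpha$ and noted that their proof should extend to $\beta=0$; see \cite{GYZ} for a second proof that $\gamma_-=\ln\lambda$. For $\beta>0$, the authors of \cite{JKL} expected their theorem to fail, but suggested that $\gamma_+=\ln\lambda$ might survive. Theorem \ref{T4} confirms both predictions, and shows that $\gamma_-=\gamma_+$ exactly when $\beta=0$.

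AL holds for a.e.\ $\theta$ as soon as $\ln\lambda>\beta$ \cite{AYZ,JL}. Hence \emph{for $\beta<\ln\lambda<2\beta$ the almost Mathieu operator is almost surely Anderson localized, while dynamical localization in expectation fails even in the polynomial sense.} The number $2\beta$ is already known as the spectral threshold at the countably many phases with $2\theta\in\alpha\Z+\Z$. It was proposed there by Avila and Jitomirskaya \cite{AJ1} and established by Liu \cite{L1,L2}. We do not use these results.

\subsection{Criterion of EDL}
Our criterion concerns the product of two values of a generalized eigenfunction. It does not presuppose point spectrum, which is absent in part of the range of Theorem \ref{T4}. Assume that $\sum_l|H_\theta(k,l)|\la l\ra^d<\infty$ for all $k$. A \emph{test sequence} is a sequence of quadruples $(n,\theta,E,\phi)$ such that $|n|\to\infty$, $E$ is in the spectrum of $H_\theta$, and
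\[
H_\theta\phi=E\phi,\qquad|\phi(k)|\le\la k\ra^d\quad(k\in\Z^d).
\]

\begin{Theorem}\label{T5}
Let $\gamma>0$ and let $\mathcal N\subset\Z^d$ be infinite. Let $\sigma_n:\Theta\to[0,1]$ satisfy $\mathbb P(\sigma_n<t)\le e^{o(|n|)}t$, uniformly in $t>0$. Suppose that every test sequence with $n\in\mathcal N$ has a subsequence on which
\begin{equation}\label{TP}
\sigma_n(\theta)\,|\phi(0)\phi(n)|\le e^{-\gamma|n|+o(|n|)} .
\end{equation}
Then $\int Q_\theta(n)\,d\mathbb P\le e^{-\gamma|n|+o(|n|)}$ for $n\in\mathcal N$.
\end{Theorem}

We call \eqref{TP} the \emph{two-point bound}. As in \cite{JKL,GYZ}, no rate is lost in the average because the small divisor $\sigma_n$ enters to the first power.

\subsection{Plan of the proof}
The factor $2$ has a simple explanation. Let $\omega=q\alpha-p$ be of size $e^{-\beta q}$. If $\theta=O(|\omega|)$, the sites $jq$ sit near an extremum of the cosine. They are coupled with strength $\lambda^{-q}$ and detuned by only $\omega^2$. The probability $|\omega|$ of such phases is paid once, whereas the factor $\lambda^{-q}\omega^{-2}$ appears at every step of length $q$.

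Section \ref{crit} proves the criterion. Section \ref{kam} proves \eqref{TP} for Bruno frequencies by a KAM scheme. It uses Eliasson's treatment of resonances \cite{E} and the elimination of nonresonant modes of Hou and You \cite{HY}. Related schemes appear in \cite{CM}, under a Bruno condition, and in \cite{GYZ,GYZ2}.

Section \ref{sub} treats $d=1$. We first turn subcriticality into sharp bounds on minors; the argument amounts to the invariance of the Fuglede--Kadison determinant under Aubry duality. At nonresonant scales we then use the interpolation method of \cite{J,BJ1,AJ2}. At resonant scales we remove at most two sites per period and take a residue in the complexified phase. Schur complements and zero counting in the phase go back to Bourgain \cite{B}. Section \ref{upper} proves the upper bounds on the rates, the main one by an exact Wronskian identity.

We do not know whether the Bruno condition is optimal for $d\ge2$, and we do not treat potentials other than the cosine.

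\section{Preliminaries}

Dividing \eqref{long} by $\lambda$ only rescales time. From now on $v=V/\lambda$ and $L_\theta=L_{v,1,\alpha,\theta}$. We write $e_k(x)=e^{2\pi ik\cdot x}$.

\subsection{Continued fraction expansion}
By a \emph{denominator} we mean one of the $q_j$, $j\ge1$. We have $q_{j+2}\ge2q_j$ and
\[
\frac1{2q_{j+1}}\le\|q_j\alpha\|\le\frac1{q_{j+1}},\qquad\|k\alpha\|\ge\|q_j\alpha\|\quad(0<|k|<q_{j+1}).
\]

\subsection{Quasi-periodic cocycles and Aubry duality}
The dual operator and its cocycle are
\[
(\widehat L_xf)_j=f_{j+1}+f_{j-1}+v(x+j\alpha)f_j,\qquad
A_E(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix}.
\]
For real $\theta$ and $x$, the operators $L_\theta$ and $\widehat L_x$ have a common spectrum $\Sigma$. Let $L_\theta\phi=E\phi$ and $\psi=\sum\phi(k)e_k$. Comparing Fourier coefficients gives
\begin{equation}\label{dual}
A_E\Psi=e^{2\pi i\theta}\Psi(\cdot+\alpha),\qquad\Psi=\big(\psi,\;e^{-2\pi i\theta}\psi(\cdot-\alpha)\big)^T .
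\end{equation}
For polynomially bounded $\phi$ this holds in the sense of distributions. The determinant of $E-\widehat L_x$ on $[0,N-1]$ is an entry of $A_{E,N}(x)=A_E(x+(N-1)\alpha)\cdots A_E(x)$.

\subsection{Global theory of one-frequency Schr\"odinger operators}\label{global}
Let $d=1$ and
\[
\cL(E,y)=\lim_{N\to\infty}\frac1N\int_\T\ln\|A_{E,N}(x+iy)\|\,dx .
\]
We define $h_*$ as the supremum of all $h\ge0$ such that $v$ is holomorphic on $|\Im x|<h$ and $\cL(E,y)=0$ for $E\in\Sigma$, $|y|<h$. The following facts hold for every irrational $\alpha$.
\begin{itemize}
\item[(F1)] For fixed $E,y$ and $\e>0$, $\sup_{x\in\T}\|A_{E,N}(x+iy)\|\le C_\e e^{(\cL(E,y)+\e)N}$ \cite{F}.
\item[(F2)] $\cL(E,y)$ is continuous in $E$ \cite{BJ2,JKS}.
\item[(F3)] For real $E$, the function $\cL(E,\cdot)$ is even, convex and piecewise linear with slopes in $2\pi\Z$. If it is a positive constant near $0$, then $E\notin\Sigma$ \cite{A}.
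\item[(F4)] If $v=2\lambda^{-1}\cos2\pi x$ and $E\in\Sigma$, then $\cL(E,y)=\max\{0,2\pi|y|-\ln\lambda\}$ \cite{A}.
\end{itemize}

\section{Criterion of EDL}\label{crit}

\begin{proof}[Proof of Theorem \ref{T5}]
Fix $\theta$. Let $\mu_{k,l}$ be the matrix elements of the spectral resolution of $H_\theta$. Put $\nu=\sum_k\la k\ra^{-2d}\mu_{k,k}$ and $F_E(k,l)=\frac{d\mu_{k,l}}{d\nu}(E)$. For $\nu$-a.e.\ $E$ this kernel is positive semidefinite, $F_E(k,k)\le\la k\ra^{2d}$, and $F_E(\cdot,0)$ solves the eigenvalue equation.

If $F_E(0,0)=0$, then $F_E(n,0)=0$. Otherwise $\phi=F_E(\cdot,0)/\sqrt{F_E(0,0)}$ satisfies $|\phi(k)|\le\la k\ra^d$ and $\phi(0)\phi(n)=F_E(n,0)$. By considering nearly extremal test sequences, we see that \eqref{TP} holds uniformly in $\theta,E,\phi$. Since $Q_\theta(n)=\int|F_E(n,0)|\,d\nu$, we get
\[
Q_\theta(n)\le\min\{1,a_n/\sigma_n(\theta)\},\qquad a_n=e^{-\gamma|n|+o(|n|)}.
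\]
The expectation of the right side is at most $e^{o(|n|)}a_n(1+|\ln a_n|)$.
\end{proof}

For $L_\theta$ we always take
\[
\sigma=\sigma_n(\theta)=\min_{|m|\le|n|^3}\|2\theta+m\cdot\alpha\|,
\]
which has the required distribution. In proving \eqref{TP} we may and will assume
\begin{equation}\label{nontriv}
\sigma,\ |\phi(0)|,\ |\phi(n)|\ \ge\ e^{-2\gamma|n|}.
\end{equation}
A quantity is \emph{negligible} if it is $O(e^{-C|n|})$ for every $C$ along the test sequence. We write $X\approx Y$ if $X-Y$ is negligible.

\section{Two-point bounds via almost reducibility}\label{kam}

In this section $\|f\|_r=\sum_k|f_k|e^{r|k|}$. For a matrix function we add the norms of the entries.

\begin{Proposition}\label{bruno}
For Bruno $\alpha$ and $\e>0$ there is $\e_0(\alpha,\e)>0$ with the following property. If $r>\e$ and $\|v\|_r\le\e_0$, then \eqref{TP} holds with $\gamma=r-\e$ on every test sequence.
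\end{Proposition}

\subsection{Quantitative almost reducibility}
Let $U_m=\diag(1,e_{-m})$. A \emph{normal form of index $m$} is a function
\[
N(x)=U_m(x+\alpha)\,N^\circ\,U_m(x)^{-1},
\]
where $N^\circ=(a_{ij})$ is a constant complex matrix. The diagonal entries of $N$ are constant, and its off-diagonal entries are multiples of $e_m$ and $e_{-m}$. Also $\det N^\circ=e_m(\alpha)\det N$.

\begin{Lemma}\label{step}
Let $K$ be an integer larger than an absolute constant, and let $\Omega=\Omega(4K)$. Let $N$ be a normal form of index $m$, and suppose
\[
|m|\le K,\qquad\|N\|_r\le10,\qquad|\det N|\ge\tfrac12,\qquad\|F\|_r\le\Omega^{-14}.
\]
Then there is $B$, with $\|B^{\pm1}\|_r\le\Omega^3$ and $\det B$ homotopic to a constant, such that
\[
B(\cdot+\alpha)^{-1}(N+F)B=N_++F_+ .
\]
Here $N_+$ is a normal form of index $|m_+|\le3K$, with $\|N_+\|_r\le\|N\|_r+\Omega^{-1}$ and $|\det N_+-\det N|\le\Omega^{-1}$. Moreover $\|F_+\|_r\le1$, and $F_+$ has no Fourier modes with $|k|\le K$.
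\end{Lemma}

\begin{proof}
Note that $\Omega\ge4K$, and put $\eta=1/(10\Omega)$. The eigenvalues $\mu_1,\mu_2$ of $N^\circ$ have moduli in $[1/20,10]$. Hence $|\mu_i-e_k(\alpha)\mu_i|\ge2\eta$ for $0<|k|\le4K$. We first arrange that
\begin{equation}\label{nr}
|\mu_i-e_k(\alpha)\mu_j|\ge\eta\qquad(i,j\in\{1,2\},\ 0<|k|\le K')
\end{equation}
for some $K'\ge|m|+K$.

If \eqref{nr} holds with $K'=2K$, nothing is needed. Otherwise $|\mu_1-e_{k_0}(\alpha)\mu_2|<\eta$ for some $0<|k_0|\le2K$, and so $|\mu_1-\mu_2|\ge\eta$. Label the eigenvalues so that $s=\mu_1-a_{22}$ has $|s|\ge\eta/2$; relabeling only changes the sign of $k_0$. The matrix
\[
P=\begin{pmatrix}1&-a_{12}/s\\a_{21}/s&1\end{pmatrix},\qquad\det P=\frac{\mu_1-\mu_2}{s},
\]
diagonalizes $N^\circ$. Since $|a_{12}|,|a_{21}|\le10e^{-r|m|}$, the function $B_0=U_mPU_m^{-1}$ satisfies $\|B_0\|_r\le C\Omega$ and $\|B_0^{-1}\|_r\le C\Omega^2$. It conjugates $N$ to $\diag(\mu_1,e_{-m}(\alpha)\mu_2)$, which has the same determinant and has norm $|\mu_1|+|\mu_2|\le\|N\|_r$. Regard this constant matrix as a normal form of index $m+k_0$. The associated eigenvalues are $\mu_1$ and $e_{k_0}(\alpha)\mu_2$. They are $\eta$-close, so \eqref{nr} now holds with $K'=4K$. We keep the names $N,F,m$. In both cases $|m|\le3K$ and $\|F\|_r\le C\Omega^{-11}$.

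The space of matrix functions is the $\ell^1$ direct sum of the four-dimensional spaces $\mathcal B_k=\{e_kU_mYU_m^{-1}:Y\text{ constant}\}$, and $\mathcal B_0$ consists of the normal forms of index $m$. The map $\mathcal DZ=NZ-Z(\cdot+\alpha)N$ preserves each $\mathcal B_k$ and has norm at most $20$. Its determinant on $\mathcal B_k$ has modulus $\prod_{i,j}|\mu_i-e_k(\alpha)\mu_j|$. Let $\mathcal P$ be the projection onto $\bigoplus_{0<|k|\le K'}\mathcal B_k$. By Cramer's rule, $\|\mathcal D^{-1}\mathcal P\|\le C\Omega^4$. Write
\[
(I+Z(\cdot+\alpha))^{-1}(N+F)(I+Z)=N+\mathcal DZ+F+\mathcal R(Z).
\]
We have $\mathcal R(0)=0$, and $\mathcal R$ has Lipschitz constant $O(\Omega^{-6})$ on the ball $\|Z\|_r\le\Omega^{-6}$. Thus $Z\mapsto-\mathcal D^{-1}\mathcal P(F+\mathcal R(Z))$ is a contraction of this ball. At its fixed point, the displayed function equals $N+O(\Omega^{-6})$ and is annihilated by $\mathcal P$. Let $N_+$ be its $\mathcal B_0$ component and $F_+$ the rest. The Fourier modes of $F_+$ have length greater than $K'-|m|\ge K$.
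\end{proof}

\subsection{Proof of Proposition \ref{bruno}}
Put $K_j=3^jK_0$, $\Omega_j=\Omega(4K_j)$, $r_0=r$ and $r_{j+1}=r_j-14K_j^{-1}\ln\Omega_{j+1}$. By the Bruno condition we can choose $K_0(\alpha,\e)$ so that all $r_j>\gamma$. Take $\e_0=\Omega_0^{-14}$.

For $E\in\Sigma$, the cocycle $A_E$ is a constant matrix of determinant $1$ and norm at most $5$, plus a term of norm at most $\e_0$. We have $\sum\Omega_j^{-1}<1/2$. Passing from $r_j$ to $r_{j+1}$ reduces the norm of $F_+$ to at most $\Omega_{j+1}^{-14}$. So Lemma \ref{step} can be iterated. For each $K=K_j$ we obtain
\[
B(\cdot+\alpha)^{-1}A_EB=N+F,\qquad\|B^{\pm1}\|_\gamma\le e^{o(K)},\quad\|N\|_\gamma\le10,\quad\|F\|_\gamma\le1,
\]
uniformly in $E$. Here $N$ has index $|m|\le3K$, and $F$ has only modes $|k|>K$. Write $\det B=e^g$ with $g$ continuous. Then $\det(N+F)=e^{g-g(\cdot+\alpha)}$, and the exponent has mean zero. Therefore $\det N=1+O(e^{-\gamma K})$.

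Along a test sequence, let $K/|n|\to\infty$ so slowly that $K\le|n|^2$ and that $\|B^{\pm1}\|_\gamma$ and $\Omega(8K)$ are $e^{o(|n|)}$. Let $\Phi=B^{-1}\Psi$, with $\Psi$ as in \eqref{dual}. The Fourier coefficients of its two components satisfy $|\Phi_a(k)|\le e^{o(|n|)}\la k\ra^d$. Set $w_k=(\Phi_1(k),\Phi_2(k-m))^T$ and $t_k=e^{2\pi i(\theta+k\cdot\alpha)}$. Then \eqref{dual} gives
\begin{equation}\label{block}
N^\circ w_k\approx t_kw_k\qquad(|k|\le4K).
\end{equation}
We claim that for $|u|,|u'|\le K$ and $a,a'\in\{1,2\}$,
\begin{equation}\label{Phi}
\sigma\,|\Phi_a(u)\Phi_{a'}(u')|\le e^{o(|n|)}\big(e^{-\gamma|u-u'|}+e^{-\gamma|n|}\big).
\end{equation}
We may assume that both coefficients have modulus at least $e^{-\gamma|n|}$. They are components of some $w_k$ and $w_{k'}$. By \eqref{block}, $\tr N^\circ\approx t+e_m(\alpha)/t$ for $t=t_k$ and for $t=t_{k'}$. Subtracting gives $(t_k-t_{k'})(t_kt_{k'}-e_m(\alpha))\approx0$. If $k\ne k'$, the left side has modulus at least $\sigma/\Omega(8K)$, contrary to \eqref{nontriv}. So $k=k'$.

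If $a=a'$, then $u=u'$ and \eqref{Phi} is trivial. Otherwise $|u-u'|=|m|$. Writing $w_k=(w^1,w^2)^T$, we get from \eqref{block}
\[
(2t_k-\tr N^\circ)\,w^1w^2\approx a_{12}(w^2)^2+a_{21}(w^1)^2 .
\]
Here $|2t_k-\tr N^\circ|\approx|t_k^2-e_m(\alpha)|\ge\sigma$ and $|a_{12}|,|a_{21}|\le10e^{-\gamma|m|}$. This proves \eqref{Phi}.

Finally, express $\phi(0)$ and $\phi(n)$ through $\Psi=B\Phi$. The terms with $|u|>K$ are negligible, and \eqref{Phi} yields \eqref{TP}.\qed

\section{Two-point bounds via subcriticality}\label{sub}

In this section $d=1$, $n>0$ and $0<\gamma<r<2\pi h_*$. A test sequence is \emph{resonant} if there are $c>0$ and denominators $q$, one for each term, such that
\begin{equation}\label{res}
q\le n/c,\qquad n\|q\alpha\|\le e^{-cq}.
\end{equation}
It is \emph{nonresonant} if it has no resonant subsequence.

\begin{Proposition}\label{nonres}
The bound \eqref{TP} holds on every nonresonant test sequence.
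\end{Proposition}

\begin{Proposition}\label{resprop}
If $\gamma<r-2\beta$, then every resonant test sequence has a subsequence on which \eqref{TP} holds.
\end{Proposition}

\subsection{Bounds on minors}
For $E\in\Sigma$, $\theta\in\R$ and $2\pi|\Im x|\le r$, consider
\begin{equation}\label{T}
(Tu)(k)=\sum_lv_le^{2\pi ilx}u(k-l)+\big(2\cos2\pi(\theta+k\alpha)-E\big)u(k).
\end{equation}
Let $T_N$ be one of two matrices. The first is the restriction of $T$ to an interval of $N$ sites. The second, with $N=q$, is the operator \eqref{T} on $\ell^2(\Z/q\Z)$ with $\alpha$ replaced by a convergent $p/q$. A minor has \emph{corank} $\kappa$ if it omits $\kappa$ rows and $\kappa$ columns.

\begin{Lemma}\label{minors}
For fixed $\kappa$, all minors of $T_N$ of corank $\kappa$ have modulus at most $e^{o(N)}$, uniformly in $E,\theta,x$.
\end{Lemma}

\begin{proof}
It suffices to consider sequences with $E\to E_0\in\Sigma$ and $x\to x_0$. Let $J_N$ be the restriction of $\widehat L_{x_0}-E_0$ to $[1,N]$. Both $T$ and $\widehat L_x-E$ have the form
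\[
\sum_lv_le^{2\pi ilx}X^l+Y+Y^{-1}-E,
\]
with unitaries satisfying $YX=e^{2\pi i\alpha}XY$. For $T$, $X$ is a shift and $Y$ is diagonal; for $\widehat L_x$ the roles are exchanged. In the cyclic case $p/q$ replaces $\alpha$.

In every case, the normalized trace of $X^aY^b$ over the $N$ sites tends to $0$ unless $a=b=0$. Approximate $v$ by trigonometric polynomials, and note that truncation changes products of banded matrices only by bounded rank. It follows that $T_N^*T_N$ and $J_N^*J_N$ have the same limiting normalized moments. Hence for fixed $\eta>0$,
\begin{equation}\label{FK}
\ln\det(T_N^*T_N+\eta^2)=\ln\det(J_N^*J_N+\eta^2)+o(N).
\end{equation}
For any square matrix $M$, the Cauchy--Binet formula gives
\begin{equation}\label{CB}
\det(M^*M+\eta^2)=\sum_\kappa\eta^{2\kappa}\sum|\text{minors of $M$ of corank }\kappa|^2 .
\end{equation}
The matrix $J_N$ is tridiagonal with off-diagonal entries $1$. So each nonzero minor is a product of determinants over disjoint intervals. Each interval ends at $N$ or just before an omitted row or column, so there are at most $2\kappa+1$ of them. By (F1) and $\cL(E_0,\Im x_0)=0$, such a minor is at most $C_\e^{2\kappa+1}e^{\e N}$. Thus
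\[
\det(J_N^*J_N+\eta^2)\le C_\e^2e^{2\e N}(1+\eta C_\e^2)^{2N}.
\]
Take $\eta=\e C_\e^{-2}$. By \eqref{FK} and \eqref{CB}, every minor of $T_N$ of corank $\kappa$ is at most $\eta^{-\kappa}e^{2\e N+o(N)}$.
\end{proof}

The parameter $x$ in \eqref{T} acts by conjugation with $\diag(e^{2\pi ikx})$. So the adjugate of $L_\theta-E$ on an interval $\Lambda$ has entries at most $e^{o(|\Lambda|)-r|k-k'|}$. Let $P_\Lambda$ be the corresponding determinant. Applying the adjugate to the equation $L_\theta\phi=E\phi$, we get
\begin{equation}\label{poisson}
|P_\Lambda|\,|\phi(u)|\le e^{o(|\Lambda|)}\sum_{k\notin\Lambda}e^{-r|k-u|}|\phi(k)|\qquad(u\in\Lambda).
\end{equation}

\subsection{Nonresonant scales}

\begin{Lemma}\label{sine}
Along a nonresonant sequence, $\|k\alpha\|\ge e^{-o(n)}$ for $0<|k|\le52n$. Moreover, uniformly over real $x$ and intervals $I$ with $|I|\le52n$, the product $\prod_{j\in I}|2\sin\pi(x+j\alpha)|$ with its smallest factor omitted is at least $e^{-o(n)}$.
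\end{Lemma}

\begin{proof}
Let $q$ be the largest denominator not exceeding $52n$, and let $\omega=\|q\alpha\|$. Nonresonance gives $n\omega\ge e^{-o(q)}$, which proves the first assertion. For $0<\eta<1/2$,
\[
\ln|2\sin\pi t|\ge\ln\big(2\sin\pi\max\{\|t\|,\eta\}\big)-\ln^+(\eta/\|t\|).
\]
The first function on the right is continuous and has nonnegative mean. Its sums over $I$ are therefore at least $-o(n)$.

For the second function, split $I$ into at most $\ell=\lceil52n/q\rceil$ blocks of length at most $q$. Within a block the points $x+j\alpha$ are $1/(2q)$-separated. Apart from the point closest to $0$, a block thus contributes at most $\sum_{i\ge1}\ln^+(4q\eta/i)\le4q\eta$. The closest points of the various blocks are $\omega$-separated. Apart from the omitted one, they contribute at most
\[
\sum_{i=1}^\ell\ln^+\frac2{i\omega}\le\ell\Big(1+\ln^+\frac2{\ell\omega}\Big)=\ell\cdot o(q)=o(n).
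\]
The total loss is $O(\eta n)+o(n)$, and $\eta$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonres}]
Let $m$ minimize $\|2\theta+m\alpha\|$ over $|m|\le26n$. By Lemma \ref{sine}, every other integer in this range gives a value at least $e^{-o(n)}$.

Let $I\subset[-13n,13n]$ be a union of two disjoint intervals with $2t$ sites in all, and put $\Lambda_j=(j-t,j+t)$. Reflection takes $L_\theta$ to the transpose of $L_{-\theta}$. Hence $P_{\Lambda_j}=p(c_j)$, where $c_j=2\cos2\pi(\theta+j\alpha)$ and $p$ is a monic polynomial of degree $2t-1$. By Lagrange interpolation, some $j\in I$ satisfies
\[
2t\,|P_{\Lambda_j}|\ge\prod_{i\in I\setminus\{j\}}|2\sin\pi(i-j)\alpha|\,|2\sin\pi(2\theta+(i+j)\alpha)| .
\]
For this $j$, Lemma \ref{sine} and \eqref{poisson} give
\begin{equation}\label{interp}
\varsigma\,|\phi(u)|\le e^{o(n)}\sum_{|k-j|\ge t}e^{-r|k-u|}|\phi(k)|\qquad(u\in\Lambda_j).
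\end{equation}
We may always take $\varsigma=\sigma$. We may take $\varsigma=1$ if $m$ is not a sum of two distinct elements of $I$.

Call $u$ a \emph{peak} if $|\phi(k)|\le|\phi(u)|e^{\gamma|k-u|}$ for all $k$. To each $k$ attach a maximizer $k^*$ of $u\mapsto|\phi(u)|e^{-\gamma|u-k|}$. It is a peak, and
\begin{equation}\label{peak}
|\phi(k)|\le|\phi(k^*)|e^{-\gamma|k-k^*|}.
\end{equation}
Fix a small $\e>0$ and let $s=\lfloor\e n\rfloor$.

We claim that any two peaks $u,w\in[-12n,12n]$ with $|u-w|\ge10s$ satisfy $|u+w-m|\le4s$. Suppose not. We may assume $|w-m/2|\ge5s$. Let $I$ consist of $[w-2s,w+2s)$, together with $[u,u+2s)$ if $u\ge m/2$ and with $(u-2s,u]$ otherwise. Then $t=3s$ and $\varsigma=1$. The index $j$ is within $2s$ of one of the two peaks. At that peak, \eqref{interp} gives $1\le e^{o(n)-(r-\gamma)s}$. This is false for large $n$, and the claim follows.

Now take $u=0^*$ and $w=n^*$. By \eqref{nontriv}, $|u|,|w|\le4n$. In view of \eqref{peak}, and since $\e$ is arbitrary, it suffices to prove
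\begin{equation}\label{uw}
\sigma\,|\phi(u)\phi(w)|\le e^{o(n)-\gamma(|u-w|-10s)} .
\end{equation}
This is trivial if $|u-w|<10s$. Otherwise the claim shows that every peak in $[-12n,12n]$ is within $10s$ of $u$ or $w$. Let $\ell=\lfloor|u-w|/2\rfloor$ and $I=[u-\ell,u+\ell)\cup[w-\ell,w+\ell)$. By symmetry, assume that $j$ lies in the first interval. Then \eqref{interp} and \eqref{peak} give
\[
\sigma|\phi(u)|\le e^{o(n)}\sup_{|k-u|\ge\ell}\la k^*\ra e^{-\gamma(|k-u|+|k-k^*|)} .
\]
The peak $k^*$ is within $10s$ of $u$, within $10s$ of $w$, or outside $[-12n,12n]$. In each case $|k-u|+|k-k^*|\ge\max\{|u-k^*|,2\ell-10s\}$. Since $|\phi(w)|\le\la w\ra$, this proves \eqref{uw}.
\end{proof}

\subsection{Resonant scales}
We prove Proposition \ref{resprop}. Let $p/q$ be the convergent from \eqref{res} and $\omega=q\alpha-p$. Then $q\to\infty$, $q=O(n)$ and $|\omega|\ge e^{-\beta q-o(q)}$.

Write $X\lesssim Y$ if $X\le e^{o(q)}Y$, and $X\asymp Y$ if also $Y\lesssim X$. A quantity is \emph{small} if it is $O(e^{-c'q})$ for some $c'>0$. For example, $n\omega$ is small. We pass to subsequences freely, so any given quantity may be assumed either small or of modulus $\gtrsim1$.

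\emph{The disc} means $\{|z|\le\varrho\}$ with $1\lesssim\varrho\le1/2$. We shrink it finitely many times. By Cauchy's estimates, bounds on the disc pass to derivatives of fixed order at the cost of a factor $e^{o(q)}$. For matrices indexed by subsets of $\Z$ we use the submultiplicative norm
\[
\|X\|_r=\sum_le^{r|l|}\sup_k|X(k+l,k)| .
\]

\smallskip\noindent\textbf{Step 1: removing at most two sites per period.}
Let $T^0(z)$ be $L_{\theta+z}-E$ with $\alpha$ replaced by $p/q$. Its Floquet matrix $\mathcal F(z,x)$ is the cyclic matrix \eqref{T} at phase $\theta+z$. The determinant is a $1/q$-periodic trigonometric polynomial of degree $q$ in $z$. This gives Chambers' formula
\begin{equation}\label{chambers}
\det\mathcal F(z,0)=\pm2\cos2\pi q(\theta+z)+\text{const}.
\end{equation}
One of its first two derivatives at $0$ has modulus at least $1$. Only the diagonal of $\mathcal F$ depends on $z$, so some principal minor of $\mathcal F(0,0)$ of corank one or two has modulus $\gtrsim1$. Choose such a minor $\Gamma$, using corank two only if all principal minors of corank one are small.

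Represent the omitted indices by a set $B\subset[-q,q]$ of diameter $\ell\le q/2$. Put $B_j=B+jq$ and $R=\bigcup_jB_j$.

Fix $r<r'<r''<2\pi h_*$. Conjugation by $\diag(e^{2\pi ik/q})$ shows that $\Gamma(0,x)$ is $1/q$-periodic in $x$. By Lemma \ref{minors} it is $\lesssim1$ for $2\pi|\Im x|\le r''$. So for $2\pi|\Im x|\le r'$ it differs from its mean by a small amount, and $|\Gamma(0,x)|\asymp1$ there. By Cramer's rule and Lemma \ref{minors}, the inverse of the corresponding submatrix has entries $\lesssim1$ on this strip.

The $(k,k')$ entry of the inverse of $T^0(0)$ restricted to $R^c$ is the Fourier coefficient of order $k-k'$ of one of those entries. Shifting the contour, we obtain
\begin{equation}\label{G0}
\big\|(T^0(0)_{R^cR^c})^{-1}\big\|_r\lesssim1 .
\end{equation}
By perturbation, we also have $|\Gamma(z,0)|\asymp1$ on the disc.

\smallskip\noindent\textbf{Step 2: the effective operator.}
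Let $J=200n$. Let $T(z)$ have hopping $v$, the diagonal of $L_{\theta+z}-E$ for $|k|\le2Jq$, and the diagonal of $T^0(z)$ elsewhere. Then $T(z)-T^0(z)$ is diagonal and small. By \eqref{G0}, the operators
\[
G(z)=(T(z)_{R^cR^c})^{-1},\qquad S(z)=T_{RR}-T_{RR^c}\,G\,T_{R^cR}
\]
are holomorphic on the disc, with $\|G\|_r,\|S\|_r\lesssim1$. For real $z$ they are Hermitian.

Let $M(z)$ be the block of $S(z)$ on $B\times B$. For small $z$ and $|j|\le J$, the translate of $T(z)$ by $jq$ agrees with $T(z+j\omega)$ on $[-Jq,Jq]$. Since $q\to\infty$, the resolvent identity gives
\begin{equation}\label{cov}
S(z)_{B_jB_j}\approx M(z+j\omega).
\end{equation}

Distinct blocks are at distance at least $q-\ell\ge q/2$. Hence $M(z)$ differs by a small amount from the Schur complement of $\mathcal F(z,0)$ onto $B$. So $f=\det M$ satisfies
\[
\Gamma(z,0)f(z)=\det\mathcal F(z,0)+\text{small}.
\]
By \eqref{chambers}, there is $\nu\le2$ such that $|f^{(\nu)}(0)|\gtrsim1$ and the derivatives of lower order are small. If $|\sin2\pi q\theta|\gtrsim1$, then $\nu\le1$.

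Shrink the disc so that the Taylor term of order $\nu$ is more than twice the rest on the boundary. By Rouch\'e's theorem, $f$ has exactly $\nu$ zeros $z_i$ in the disc, and they are small. Put $z_i=1$ for $\nu<i\le2$. The maximum principle gives
\begin{equation}\label{f}
|f(z)|\asymp|z-z_1|\,|z-z_2|\quad\text{on the disc}.
\end{equation}

\smallskip\noindent\textbf{Step 3: inverting one block.}
Let $\rho(z)=\min_i|z-z_i|$. We claim that
\begin{equation}\label{M}
\|M(z)^{-1}\|_\gamma\lesssim\frac1{|f(z)|},\qquad
\|M(z)^{-1}\|_\gamma\lesssim\frac1{\rho(z)}+\frac{e^{-(r-\gamma)\ell}}{\rho(z)^2}.
\end{equation}
The first bound is Cramer's rule. It implies the second if $\ell=o(q)$.

Otherwise we may assume that $\tau=e^{-r\ell}$ is small. Then $B$ has two points, and the off-diagonal entries of $M$ are $\lesssim\tau$. Call the diagonal entries $a$ and $b$. Up to small errors, $a(0)$ and $b(0)$ are principal minors of corank one divided by $\Gamma$. By our choice of $\Gamma$ they are small. Hence $\nu=2$ and $f''(0)=2a'(0)b'(0)+\text{small}$. After shrinking the disc, $|a'|\asymp|b'|\asymp1$ on it. Now
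\[
|a'b+ab'|\lesssim|f'|+\tau^2,\qquad|a'b\cdot ab'|\lesssim|f|+\tau^2 .
\]
These bounds on a sum and a product imply
\[
|a|,|b|\lesssim|f'|+|f|^{1/2}+\tau\lesssim\max_i|z-z_i|+\tau .
\]
Cramer's rule and \eqref{f} give the second bound in \eqref{M}.

\smallskip\noindent\textbf{Step 4: inverting many blocks.}
For $\cJ\subset[-J,J]$, let $S_\cJ$ be the restriction of $S$ to $\bigcup_{j\in\cJ}B_j$. Call a small $z$ \emph{regular for $\cJ$} if $\rho(z+j\omega)\ge|\omega|/100$ for all $j\in\cJ$. Write $S_\cJ=\mathbf M+\mathbf O$, where $\mathbf M=\bigoplus_{j\in\cJ}M(z+j\omega)$. By \eqref{cov}, $\|\mathbf O\|_\gamma\lesssim e^{-(r-\gamma)(q-\ell)}$. At a regular point, \eqref{M} gives
\[
\|\mathbf M^{-1}\mathbf O\|_\gamma\lesssim\frac{e^{-(r-\gamma)q/2}}{|\omega|}+\frac{e^{-(r-\gamma)q}}{\omega^2}.
\]
Both terms are small because $r-\gamma>2\beta$. So at regular points
\begin{equation}\label{Sinv}
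\|S_\cJ(z)^{-1}\|_\gamma\lesssim\max_{j\in\cJ}|f(z+j\omega)|^{-1}\lesssim\omega^{-2}.
\end{equation}
If a circle consists of regular points, the homotopy $\mathbf M+t\mathbf O$ shows that $\det S_\cJ$ and $\prod_{j\in\cJ}f(\cdot+j\omega)$ have equally many zeros inside it.

\smallskip\noindent\textbf{Step 5: approximate null vectors.}
The point $0$ is regular for the set $\cJ_0$ obtained from $[-J,J]$ by deleting at most two exceptional indices. By \eqref{Sinv} and block inversion, the restriction of $T(0)$ to $R^c\cup\bigcup_{j\in\cJ_0}B_j$ has an inverse with $\|\cdot\|_\gamma\lesssim\omega^{-2}$. Also $T(0)\phi$ is polynomially bounded and vanishes on $[-2Jq,2Jq]$. Applying the inverse, we see that $\phi(k)$ is negligible whenever $|k|\le6nq$ and $k$ is at distance at least $nq/2$ from the exceptional blocks.

Choose $N\in\{n,3n,5n\}$ such that $\big|N-|j|\big|\ge n$ for each exceptional $j$. Then $\phi$ is negligible within $nq/4$ of $\pm Nq$. So $\varphi=\phi\,1_{[-Nq,Nq]}$ satisfies
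\[
(L_\theta-E)\varphi\approx0,\qquad e^{-2\gamma n}\le\|\varphi\|_{\ell^2}\le e^{o(n)} .
\]
With $\xi=\varphi|_R$, it follows that
\begin{equation}\label{xi}
S(0)\xi\approx0,\qquad\varphi|_{R^c}\approx-G(0)T_{R^cR}\,\xi,\qquad\|\xi\|_{\ell^2}\ge e^{-O(n)} .
\end{equation}
The reflected vector $\varphi_m(k)=\overline{\varphi(m-k)}$ satisfies $(L_{\theta+\zeta}-E)\varphi_m\approx0$, where $\zeta\equiv-2\theta-m\alpha\pmod1$. If $\zeta$ is small and $|m|\le101nq$, then \eqref{xi} therefore holds at $z=\zeta$ for $\varphi_m$ and $\xi_m=\varphi_m|_R$.

\smallskip\noindent\textbf{Step 6: the contour.}
Around any small center there is a circle of regular points with radius between $0.3|\omega|$ and $0.4|\omega|$. Indeed, a disc of radius $0.41|\omega|$ contains at most one point of each progression $z_i+\omega\Z$. Let $\sigma_0=\min_{|m|\le q}\|2\theta+m\alpha\|\ge\sigma$.

\emph{Case A: $\sigma_0\le100n|\omega|$.} Adding a multiple of $q$ to the minimizer, we find $|m|\le101nq$ with $\sigma\le|\zeta|\le|\omega|/2$. Take $\cJ=[-J,J]$ and a circle as above centered at $\zeta/2$. It encloses $0$, $\zeta$, and at most two zeros of $\det S_\cJ$. On it $\|S_\cJ^{-1}\|_\gamma\lesssim\omega^{-2}$.

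\emph{Case B: $\sigma_0>100n|\omega|$.} Take $\cJ=[-7n,7n]$. By \eqref{Sinv} and \eqref{xi}, the point $0$ is not regular for $\cJ$. So we may assume $|z_1|\le8n|\omega|$.

We claim that $|z_2|\ge0.9\sigma_0$. If $\sigma_0\gtrsim1$, then $\|2q\theta\|/q\ge\sigma_0-|\omega|\gtrsim1$, so $\nu\le1$ and $z_2=1$. If $\sigma_0$ is small, take $|m|\le q$ with $|\zeta|=\sigma_0$. The vector $\xi_m$ shows that $\zeta$ is not regular for $\cJ$. Some $z_i$ is then within $8n|\omega|$ of $\zeta$, and it cannot be $z_1$. This proves the claim.

Take a circle as above centered at $0$. By the claim, it encloses at most one zero of $\det S_\cJ$. By \eqref{f} and \eqref{Sinv}, $\|S_\cJ^{-1}\|_\gamma\lesssim(|\omega|\sigma_0)^{-1}$ on it.

\smallskip\noindent\textbf{Step 7: the residue.}
Let $\Pi$ be the monic polynomial whose roots are the enclosed zeros of $\det S_\cJ$, with multiplicity. Then $Y=\Pi S_\cJ^{-1}$ is holomorphic inside the circle. Both $Y$ and $Y'(0)$ are bounded by $e^{O(n)}$. From $YS_\cJ=\Pi$ and \eqref{xi} we get $\Pi(0)\approx0$.

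In Case A we also get $\Pi(\zeta)\approx0$. Since $|\zeta|\ge\sigma\ge e^{-2\gamma n}$, it follows that $\deg\Pi=2$ and $\Pi'(0)\approx-\zeta$. In Case B, $\deg\Pi=1$ and $\Pi'=1$. In both cases the maximum principle yields
\begin{equation}\label{Y}
\frac{|Y(0)(u,w)|}{|\Pi'(0)|}\lesssim\frac{e^{-\gamma|u-w|}}\sigma .
\end{equation}

By Jacobi's identity, each $2\times2$ minor of $S_\cJ^{-1}$ is a holomorphic function divided by $\det S_\cJ$. So each $2\times2$ minor of $Y$ is $\Pi$ times a holomorphic function, which is $e^{O(n)}$ by the maximum principle. Thus all $2\times2$ minors of $Y(0)$ are negligible.

Put $g=S_\cJ'(0)\xi$, so that $\|g\|_{\ell^2}\le e^{o(n)}$. Differentiate $YS_\cJ=S_\cJ Y=\Pi$ at $0$, and use that $S_\cJ(0)$ and $S'_\cJ(0)$ are Hermitian. This gives $Y(0)g\approx\Pi'(0)\xi$ and $g^*Y(0)\approx\Pi'(0)\xi^*$. Therefore
\begin{align*}
\Pi'(0)^2\,\xi(u)\overline{\xi(w)}&\approx(Y(0)g)(u)\,(g^*Y(0))(w)\\
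&\approx Y(0)(u,w)\,g^*Y(0)g\approx\Pi'(0)\,Y(0)(u,w)\,g^*\xi .
\end{align*}
By \eqref{Y}, $\sigma|\xi(u)\xi(w)|\le e^{o(n)-\gamma|u-w|}$ up to a negligible term. By \eqref{xi}, $\varphi\approx X\xi$ for a matrix $X$ with $\|X\|_\gamma\lesssim1$, so the same estimate holds for $\varphi$. Since $\varphi=\phi$ at $0$ and $n$, this is \eqref{TP}.\qed

\section{Upper bounds on the decay rates}\label{upper}

We use two consequences of the spectral theorem. By Fourier inversion,
\begin{equation}\label{fourier}
|\la\delta_n,f(H_\theta)\delta_0\ra|\le C\|f\|_{C^2}D_\theta(n)
\end{equation}
for $f$ supported in a fixed compact set. By time averaging, $|\la\delta_n,P\delta_0\ra|\le D_\theta(n)$ for every eigenprojection $P$ of $H_\theta$.

\begin{Lemma}\label{cap}
Let $H_\theta$ be the Laplacian on $\Z^d$ plus a potential. Suppose there are monic polynomials $p_N$ of degree $N$ with $|p_N|\le Ce^{aN}$ on a fixed complex neighborhood of the spectrum. Then $\gamma_+\le a$.
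\end{Lemma}

\begin{proof}
The entry $\la\delta_n,p_{|n|}(H_\theta)\delta_0\ra$ counts the shortest paths from $0$ to $n$, so it is at least $1$. Apply \eqref{fourier} to $p_{|n|}$ times a fixed cutoff. This gives $D_\theta(n)\ge ce^{-a|n|}$.
\end{proof}

\begin{Lemma}\label{converse}
If $d=1$, the operators $L_\theta$ satisfy $\gamma_-\le2\pi h_*$.
\end{Lemma}

\begin{proof}
Let $0<\gamma<\gamma_-$. By \eqref{fourier}, $|v_k|\le Ce^{-\gamma|k|}$. For a.e.\ $\theta$ and all $k,l$ we have $\sup_t|\la\delta_k,e^{-itL_\theta}\delta_l\ra|\le C_{\theta,l}e^{-\gamma|k|}$. Fix such a $\theta$. By the RAGE theorem, $L_\theta$ has pure point spectrum. So a dense set of $E\in\Sigma$ has eigenfunctions that are $O(e^{-\gamma|k|})$.

For these $E$, the function $\Psi$ in \eqref{dual} is holomorphic on $2\pi|\Im x|<\gamma$ and not identically zero. At almost every point of each horizontal line in this strip, it gives a nonzero orbit of the cocycle that is bounded in both time directions. By Oseledets' theorem, $\cL(E,y)=0$ for $2\pi|y|<\gamma$. By (F2) this extends to all $E\in\Sigma$.
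\end{proof}

\begin{Proposition}\label{obstruction}
Consider the almost Mathieu operator with $0<\beta\le\infty$. Let $\gamma\ge0$, and suppose that
\[
\int_\T\sum_k\la k\ra^se^{\gamma|k|}D_\theta(k)\,d\theta<\infty\quad\text{for every }s .
\]
Then $\gamma\le\ln\lambda-2\beta$.
\end{Proposition}

\begin{proof}
Take convergents $p/q$ for which $\omega=q\alpha-p$ satisfies $q^{-1}\ln(1/|\omega|)\to\beta$. Fix $0<\e<1/2$, a large even integer $\ell$, and $s\ge2\ell+2+10/\e$. Put $\rho=|\omega|^{-\e}$, and let $q$ be large.

\emph{An eigenfunction at a nearly symmetric phase.} By Chebyshev's inequality there is $\theta\in[\rho|\omega|,2\rho|\omega|]$ with
\[
D_\theta(k)\le|\omega|^{-1}\la k\ra^{-s}e^{-\gamma|k|}\quad\text{for all }k.
\]
At all times, at least half the mass of $e^{-itL_\theta}\delta_0$ then lies in $[-\rho,\rho]$. The eigenvalues are simple, so Wiener's theorem gives $\sum_\phi\sum_{|k|\le\rho}|\phi(0)\phi(k)|^2\ge1/2$, where $\phi$ runs over the normalized eigenfunctions. By Bessel's inequality, one of them has $|\phi(0)|^2\ge1/(4\rho+2)\ge\omega^2$. Since $|\phi(0)\phi(k)|\le D_\theta(k)$, it satisfies
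\begin{equation}\label{eig}
|\phi(k)|\le\omega^{-2}\la k\ra^{-s}e^{-\gamma|k|},\qquad\sum_k|k|\,|\phi(k)|^2\le\rho+1 .
\end{equation}

\emph{A Wronskian identity.} Let $E$ be its eigenvalue, $\psi=\sum\phi(k)e_k$ and $f_j(x)=e^{2\pi ij\theta}\psi(x+j\alpha)$. By \eqref{dual}, $W_j=\Im(f_j\overline{f_0})$ solves $\widehat L_xW=EW$ with $W_0=0$. The Wronskian $W_1$ is invariant under $x\mapsto x+\alpha$, so it is a constant $w$. Hence $W_j=wP_{j-1}$, where $P_{j-1}(x)$ is the determinant of $E-\widehat L_x$ on $[1,j-1]$. Taking the $n$-th Fourier coefficient gives, for $j\ge1$,
\begin{equation}\label{W}
\sum_k\phi(k+n)\overline{\phi(k)}\,\sin2\pi j\big(\theta+(k+\tfrac n2)\alpha\big)=e^{-\pi ijn\alpha}\,w\,\widehat P_{j-1}(n).
\end{equation}
Since $v=2\lambda^{-1}\cos2\pi x$, the function $P_j$ is a trigonometric polynomial of degree $j$, with $|\widehat P_j(j)|=\lambda^{-j}$. Also $|P_j|\le C_0^j$, where $C_0>1$ depends only on $\lambda$.

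First take $n=0$ and $j=q$. By \eqref{eig}, the left side of \eqref{W} is at least $\sin2\pi q\theta-2\pi|\omega|(\rho+1)\ge|\omega|$. Thus
\begin{equation}\label{w}
|w|\ge C_0^{-q}|\omega| .
\end{equation}
Next take $n=\ell q$. The right side of \eqref{W} vanishes for $1\le j\le n$, and has modulus $|w|\lambda^{-n}$ for $j=n+1$. The function $(2\cos2\pi qt-2)^\ell\sin2\pi t$ equals $\sin2\pi(n+1)t$ plus a combination of the $\sin2\pi jt$ with $1\le j\le n$. At $t=\theta+(k+n/2)\alpha$ we have $\|qt\|\le(2q\rho+|k|+n)|\omega|$. Using \eqref{eig}, we obtain
\begin{align*}
|w|\lambda^{-\ell q}&\le\sum_k|\phi(k+n)\phi(k)|\,\big(2\pi(2q\rho+|k|+n)|\omega|\big)^{2\ell}\\
&\le C_\ell\,\omega^{-4}e^{-\gamma\ell q}(q\rho|\omega|)^{2\ell}.
\end{align*}
Insert \eqref{w}, take logarithms, divide by $q$ and let $q\to\infty$. The result is
\[
\big(2\ell(1-\e)-5\big)\beta\le\ell(\ln\lambda-\gamma)+\ln C_0 .
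\]
In particular $\beta<\infty$. Divide by $\ell$, and let $\ell\to\infty$ and $\e\to0$.
\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{T2}]
By covariance, $\int Q_\theta(-n)\,d\theta=\int Q_\theta(n)\,d\theta$, so we only consider $n>0$. Let $0<\gamma<2\pi h_*-2\beta$, and choose $r\in(\gamma+2\beta,2\pi h_*)$. Propositions \ref{nonres} and \ref{resprop} verify the hypothesis of Theorem \ref{T5}. Hence $\gamma_-\ge\gamma$. The bound $\gamma_-\le2\pi h_*$ is Lemma \ref{converse}.

For $\gamma_+$, let $\alpha$ be any irrational number and put $n_k=\lfloor q_{k+1}/k\rfloor$. Fix $c>0$ and let $k$ be large. If $q_j\le n_k/c$, then $j\le k$ and
\[
n_k\|q_j\alpha\|\ge\frac{q_{k+1}}{3k\,q_{j+1}} .
\]
For $j\le k/2$ this exceeds $1$. For $j>k/2$ it is at least $1/(3k)>e^{-cq_j}$. So every test sequence with $n\in\{n_k\}$ is nonresonant. Proposition \ref{nonres} and Theorem \ref{T5} give $\gamma_+\ge2\pi h_*$.
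\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For (1), we have $\|v\|_{2\pi h-\pi\e}\le C(d,\e)|V|_h/\lambda$ in the norm of Section \ref{kam}. Apply Proposition \ref{bruno} with loss $\pi\e$, and then Theorem \ref{T5}.

For (2), recall that the powers of the free transfer matrix grow at most linearly for $E\in[-2,2]$. Hence there is $N=N(\e)$ such that, if $|v|_h$ is small in terms of $\e$ alone, then $\|A_{E,N}(x)\|\le e^{\pi\e N}$ for all $E\in\Sigma$ and $|\Im x|<h$. So $\cL(E,y)\le\pi\e$ for $|y|<h$. By (F3), a nonzero slope at a point of $[0,h-\e)$ would contradict this bound. Thus $\cL(E,\cdot)$ is constant on $|y|<h-\e$, and by (F3) the constant is $0$. Therefore $h_*\ge h-\e$, and Theorem \ref{T2} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Here $\|v\|_r=2de^r/\lambda$. Take $r=\ln(\lambda\,\e_0(\alpha,1)/2d)$. Proposition \ref{bruno} and Theorem \ref{T5} give $\gamma_-\ge r-1$, a bound that is trivial when $r\le1$. The spectrum lies in $[-2(\lambda+d),2(\lambda+d)]$. The monic Chebyshev polynomials of this interval satisfy the hypothesis of Lemma \ref{cap} for every $a>\ln(\lambda+d)$.
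\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By (F4), $2\pi h_*=\ln\lambda$. Theorem \ref{T2} gives
\[
\max\{0,\ln\lambda-2\beta\}\le\gamma_-\le\ln\lambda\le\gamma_+ .
\]
Let $\e>0$. By (F1), submultiplicativity and compactness, $\|A_{E,N}(0)\|\le Ce^{\e N}$ for $E$ in a complex neighborhood of $\Sigma$. So the monic polynomials $\det(E-\lambda\widehat L_0)|_{[0,N-1]}$ satisfy the hypothesis of Lemma \ref{cap} with $a=\ln\lambda+\e$. Hence $\gamma_+=\ln\lambda$.

If $\beta=0$, the proof is complete. Let $\beta>0$. If $\gamma_->0$, then Proposition \ref{obstruction} applies to every $\gamma\in[0,\gamma_-)$ and gives $\gamma_-\le\ln\lambda-2\beta$. This proves the formula for $\gamma_-$.

Finally, if $\ln\lambda<2\beta$, the same proposition with $\gamma=0$ shows that $\int\sum_k\la k\ra^sD_\theta(k)\,d\theta=\infty$ for some $s$. This implies \eqref{sdl} with exponent $s+2$.
\end{proof}

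\end{document}
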